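\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[titletoc]{appendix}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\relu}{\operatorname{ReLU}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{ReLU Networks\\ and Polyhedral Lagrangian Submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we compare smooth Lagrangian submanifolds of $\R^{2n}$ with polyhedral ones, which consist of finitely many Lagrangian simplices. We first use a ReLU network to absorb the gradient jumps of a finite element interpolant. This gives a stable cutoff theorem for $C^1$ piecewise quadratic functions in every dimension. We deduce that every smooth Lagrangian immersion or embedding of a closed manifold is a $C^1$ limit of polyhedral ones, and that the same holds for isotropic surfaces of any topological type. The earlier approximation theorems concern two-dimensional tori. We then extend the construction to conical points. Combined with the Lagrangian caps of Eliashberg and Murphy, it shows that Gromov's theorem on exact Lagrangians fails for polyhedra. In fact, $\R^{2n}$ contains an embedded polyhedral Lagrangian $n$-sphere if and only if $n\ne2$. Finally, we disprove a conjecture of Jauberteau and Rollin on the homotopy type of the space of polyhedral isotropic immersions, both for a fixed subdivision and in the limit over all subdivisions.
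\end{abstract}

\section{Introduction}

A submanifold of $\R^{2n}$ is isotropic if the standard symplectic form vanishes on it, and Lagrangian if in addition it has dimension $n$. To compute with such objects, one would like to replace them by simplicial complexes whose simplices are exactly isotropic. Linear finite element interpolation does not achieve this. Each triangle of the grid imposes a quadratic equation on the nodal values, and Moser's argument, which corrects such errors in the smooth theory, does not preserve piecewise linearity. See \cite{BD,JR} for accounts of these difficulties.

There are few approximation results. Gratza \cite{Gratza} approximated compactly supported Hamiltonian diffeomorphisms of $\R^{2n}$ uniformly by piecewise linear symplectic maps. Jauberteau, Rollin and Tapie \cite{JRT} approximated isotropic $2$-tori uniformly by polyhedral ones. Rollin \cite{Rollin} improved this to $C^1$ approximation, and Etourneau \cite{Etourneau} gave a simpler proof. In the opposite direction, the smoothing of special polyhedral Lagrangian surfaces is studied in \cite{FirstProof,AN}. Jauberteau and Rollin \cite[\S1.3]{JR} suggested that the Gromov--Lees theorem on isotropic immersions should have a polyhedral version, and they stated a conjecture for surfaces. They also asked whether the polyhedral theory has exotic phenomena \cite[\S1.1]{JR}.

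These works leave two basic questions open.
\begin{enumerate}
\item Can a closed smooth Lagrangian of arbitrary dimension and topological type be approximated by polyhedral Lagrangians?
\item Do polyhedral Lagrangians obey the same obstructions and the same classification as smooth ones?
\end{enumerate}

The answer to the first question is yes (Theorem~\ref{thm:main}): {\it every smooth Lagrangian immersion of a closed manifold in $\R^{2n}$ is a $C^1$ limit of polyhedral Lagrangian immersions, which are embeddings if the given map is one.} The theorem also covers all closed isotropic surfaces in every $\R^{2n}$. The existence and density parts of the Gromov--Lees theorem therefore hold for polyhedra.

The answer to the second question is no (Theorems~\ref{thm:exact} and~\ref{thm:sphere}): {\it for every $n\ge3$, there is an embedded polyhedral Lagrangian sphere in $\R^{2n}$, and every closed orientable smooth manifold of dimension $n=3$ or $4$ embeds in $\R^{2n}$ as an exact polyhedral Lagrangian.} By Gromov's theorem \cite{Gromov85}, none of these has a smooth counterpart. The symplectic input here is a theorem of Eliashberg and Murphy \cite{EM}, and our contribution is the passage to finitely many flat simplices. We also show that the conjecture of Jauberteau and Rollin is false (Theorem~\ref{thm:JR}).

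Our method comes from the comparison of ReLU networks and finite elements by He, Li, Xu and Zheng \cite{HLXZ}. They observe that the gradient of a network with one hidden layer jumps along entire hyperplanes, so that such a network cannot be local. More layers remove this obstruction: the nodal basis function of a convex patch is
\begin{equation}\label{eq:hat}
\phi=\max\Big\{0,\min_j g_j\Big\},
\end{equation}
where the $g_j$ are its affine pieces. We use both observations. Locally, the Lagrangians that we construct are graphs of gradients of $C^1$ piecewise quadratic functions, and the main difficulty is to cut off such a function within its class. Quadratic finite elements give a cutoff that is only continuous. Its gradient jumps are dominated by those of a small convex network with one hidden layer. An outer layer, as in \eqref{eq:hat}, switches this network off on the convex patch where the function must stay unchanged. A difference of two Moreau envelopes then restores $C^1$ regularity.

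The other ingredients are classical. The envelopes go back to \cite{Moreau,LL}, and their compatibility with convex piecewise quadratic functions is treated in \cite{RW}. Piecewise quadratic $C^1$ interpolants of finite data were constructed in \cite{Wells,PS,WP}. Our induction over charts follows the pattern of Whitehead's triangulation theorem \cite{Whitehead}.

The paper is arranged as follows. We fix notation in \S\ref{sec:prelim} and prove the cutoff theorem in \S\ref{sec:cutoff}. The first question is answered in \S\ref{sec:approx}. Conical points are added in \S\ref{sec:cone}, and the second question is answered in \S\ref{sec:exotic}. Some closing remarks are in \S\ref{sec:conclusion}. The appendix proves three elementary lemmas.

\section{Splines, envelopes and isotropic maps}\label{sec:prelim}

In this section, we collect the definitions and the standard facts that we need.

\subsection{Finite elements and splines}
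Let $Q_t=[-t,t]^d$ and $\relu(t)=\max\{0,t\}$. We write $A_r$ for the closed $r$-neighborhood of a set $A\subset\R^d$. On $W^{2,\infty}(\R^d)$ we use the norm
$$
\|W\|=\max\{\sup|W|,\ \sup|\nabla W|,\ \Lip\nabla W\}.
$$
A continuous function is {\it piecewise quadratic near $x$} if a neighborhood of $x$ is a finite union of convex polytopes, on each of which the function is a polynomial of degree at most two. If it is also $C^1$ near $x$, we call it a {\it spline near $x$}. Continuous piecewise linear (CPWL) maps are defined in the same way. A property holds near a set if it holds near each point of that set. Note that no grid is fixed in these definitions.

We use the edgewise subdivision $\T_N$ of a finite triangulation $\T$ with ordered vertices \cite{Freudenthal,EG}. It cuts each simplex along the hyperplanes on which a sum of consecutive barycentric coordinates lies in $N^{-1}\mathbb Z$. The grids $\T_N$ are conforming and uniformly shape regular, with mesh size $O(N^{-1})$. For a grid in $\R^d$, all the facets of $\T_N$ lie in $O(N)$ hyperplanes.

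\begin{lemma}\label{lem:select}
Let $u$ be a continuous map from a neighborhood of $x\in\R^d$ to $\R^{d'}$. If its graph lies in finitely many affine $d$-planes, then $u$ is CPWL near $x$.
\end{lemma}

\begin{lemma}\label{lem:lip}
Let $u_k\to u$ and $v_k\to v$ in $W^{1,\infty}_{\rm loc}$, where $u$ and $v$ are smooth.
\begin{enumerate}
\item If $u\circ v$ is defined, then $u_k\circ v_k\to u\circ v$ in $W^{1,\infty}_{\rm loc}$.
\item If $u$ is an immersion, every point has a neighborhood, independent of $k$, on which $u_k$ is injective for large $k$.
\item If $u=\id$ near $Q_{10}$, then for large $k$ the map $u_k|_{Q_{10}}$ is bi-Lipschitz and its image contains $Q_9$. The inverses tend to $\id$ in $W^{1,\infty}(Q_9)$.
\end{enumerate}
\end{lemma}

\subsection{The Moreau envelope}
Call $F:\R^d\to\R$ {\it admissible} if it is Lipschitz and $F(y)+\frac14|y|^2$ is convex. For such $F$, put
$$
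\E F(x)=\min_{y}\Big\{F(y)+\frac12|x-y|^2\Big\}.
$$
The function in braces is strongly convex. We denote its minimizer by $P_F(x)$.

\begin{lemma}\label{lem:moreau}
Let $F$ and $G$ be admissible.
\begin{enumerate}
\item $\E F$ is $C^1$ and $\nabla\E F=\id-P_F$. Moreover $\Lip P_F\le2$ and $|P_F(x)-x|\le\Lip F$.
\item If $F=G$ near $P_G(x)$, then $\E F(x)=\E G(x)$.
\item If $F$ is piecewise quadratic near $P_F(x)$, then $\E F$ is a spline near $x$.
\end{enumerate}
\end{lemma}

\subsection{Smooth and polyhedral isotropic maps}
We use coordinates $(q,p)$ on $\R^{2n}=\C^n$ and the form $\omega=\sum_i dq^i\wedge dp^i$. A locally Lipschitz map $f$ from a manifold to $\R^{2n}$ is {\it isotropic} if $f^*\omega=0$ almost everywhere.

A {\it polyhedral isotropic immersion} of a closed triangulated manifold is a continuous, locally injective map that is affine and isotropic on each simplex. It is an embedding if it is injective, and it is Lagrangian if the manifold has dimension $n$. The {\it periods} of an isotropic immersion are the integrals of $p\cdot dq$ over the images of loops. The immersion is {\it exact} if they all vanish.

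A {\it smooth triangulation} is a triangulation that embeds each closed simplex smoothly \cite{Whitehead}. For maps that are smooth on the simplices of its subdivisions, convergence in $W^{1,\infty}$ is the usual $C^1$ convergence: the maps and their differentials on all simplices converge uniformly.

\section{Cutting off a spline with a ReLU network}\label{sec:cutoff}

In this section, we localize a function without destroying the property of being a spline. The bound that we obtain does not depend on the number or the shape of the pieces. This independence is what allows the construction to be iterated.

Fix a smooth function $\chi$ that equals $1$ on $Q_5$ and is supported in $Q_6$.

\subsection{A convex network that absorbs gradient jumps}

\begin{lemma}\label{lem:network}
Let $h\in W^{2,\infty}(\R^d)$ be a spline near a compact set $B$, and let $r>0$. There are a Lipschitz function $E$ and a convex CPWL function $G\ge0$ such that
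\begin{enumerate}
\item $E=G=0$ on $Q_2$, and $E=0$ outside $Q_7$;
\item $\chi h+E$ is piecewise quadratic near $B$;
\item $\Lip E+\Lip G\le r/4$;
\item $E+G+\frac18|y|^2$ is convex on $\R^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a finite union of cubes $\Omega$ such that $B\subset\Int\Omega$ and $h$ is a spline near $\Omega$. Choose a triangulation $\T$ of $\Omega$ such that $h$ is quadratic on each simplex. Let $\psi\in C_c^\infty(\Int\Omega)$ equal $1$ near $B$. Let $I_N$ be the continuous quadratic Lagrange interpolation on $\T_N$, and put
$$
E=\psi\cdot\big(I_N(\chi h)-\chi h\big),
$$
extended by zero. This function is continuous, and (2) holds.

The function $\chi h$ is smooth on each simplex of $\T$. The usual interpolation estimate \cite{Ciarlet} therefore gives, on each simplex of $\T_N$,
\begin{equation}\label{eq:interp}
|D^jE|\le C_0N^{j-3},\qquad j=0,1,2,
\end{equation}
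where $C_0$ does not depend on $N$. The interpolation is exact on the simplices that lie in $Q_5$ or miss $Q_6$. Thus, for large $N$, we have $E=0$ on $Q_4$ and outside $Q_7$.

Let $\{\ell_i=0\}$, $1\le i\le m=O(N)$, be the distinct hyperplanes spanned by the facets of $\T_N$, with $|\nabla\ell_i|=1$. Consider the network with one hidden layer
$$
G_0=\alpha\sum_{i=1}^m\relu(\ell_i),\qquad \alpha=2C_0N^{-2}.
$$
We have $\Lip G_0=O(N^{-1})$. Since all the hyperplanes meet $\Omega$, we also have $\sup_{Q_2}G_0=O(N^{-1})$.

We claim that, for large $N$,
\begin{equation}\label{eq:convex}
E+G_0+\tfrac18|y|^2\quad\text{is convex on }\R^d.
\end{equation}
Restrict this function to a line with unit direction $e$ that crosses the hyperplanes transversally and one at a time. Between crossings, its second derivative is at least $\frac14-C_0N^{-1}\ge0$. Consider a crossing of $\{\ell_i=0\}$. The jump of $\nabla E$ there is normal to the hyperplane, because $E$ is continuous, and it has length at most $\alpha$ by \eqref{eq:interp}. So the slope of $E$ drops by at most $\alpha|e\cdot\nabla\ell_i|$, while the slope of $G_0$ rises by exactly this amount. The restriction is therefore convex. Such lines are dense, which proves \eqref{eq:convex}.

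The creases of $G_0$ may run through $Q_2$, and we remove them there by a further layer. The nodal basis function of the patch $Q_3$, with its node at the origin, is given by \eqref{eq:hat} with the $2d$ affine functions $g_j=1\pm y_i/3$. Put
$$
\rho=-\min_jg_j=\frac{|y|_\infty}{3}-1,
\qquad
G=\relu\Big(G_0+\frac r4\rho\Big).
$$
The function $G$ is convex, CPWL and nonnegative. On $Q_2$ we have $\rho\le-\frac13$, so $G=0$ there for large $N$. This completes (1). Also $\Lip E+\Lip G\le r/12+O(N^{-1})$, which gives (3).

In the interior of $Q_4$, the function in (4) is convex because $E=0$. Outside $Q_3$ we have $G=G_0+\frac r4\rho$, so that function is locally convex by \eqref{eq:convex}. These two open sets cover $\R^d$, and (4) follows.
\end{proof}

\subsection{The cutoff theorem}

\begin{theorem}\label{thm:cutoff}
For each $d$ and each $r\in(0,1]$ there is a constant $C$ with the following property. Let $A\subset\R^d$ be compact, and let $W\in W^{2,\infty}(\R^d)$ be a spline near $A_r$. Then there is $\widetilde W\in W^{2,\infty}(\R^d)$ which is a spline near $A$ and satisfies
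$$
\widetilde W=W\ \text{ on }Q_1,\qquad
\widetilde W=0\ \text{ outside }Q_8,\qquad
\|\widetilde W\|\le C\|W\|.
$$
\end{theorem}

\begin{proof}
Choose $C_\chi\ge1$ such that $\|\chi h\|\le C_\chi\|h\|$ for all $h$, and let $\delta=r/(16C_\chi)$. After multiplying $W\neq0$ by a constant, we may assume that $\|W\|=\delta$.

We first write $W$ as an envelope. The function $-W$ is admissible, and we put $h=-\E(-W)$. The map $Y=\id-\nabla W$ is a homeomorphism of $\R^d$, and its inverse $P_{-W}$ has Lipschitz constant at most $(1-\delta)^{-1}$. By Lemma~\ref{lem:moreau}(1),
$$
h(Y(x))=W(x)-\tfrac12|\nabla W(x)|^2,\qquad
\nabla h(Y(x))=\nabla W(x).
$$
Hence $\|h\|\le2\delta$, so $h$ is admissible. The second identity shows that $P_h=Y$, and the first then shows that $\E h=W$. Since $P_{-W}$ moves points by at most $\delta\le r/2$, Lemma~\ref{lem:moreau}(3) shows that $h$ is a spline near $A_{r/2}$.

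Apply Lemma~\ref{lem:network} with $B=A_{r/2}$, and put
$$
F=\chi h+E+G.
$$
We have $\|\chi h\|\le r/8$, so $\chi h+\frac18|y|^2$ is convex. Thus $F$ and $G$ are admissible, and both have Lipschitz constant at most $r/2$. Define
$$
\widetilde W=\E F-\E G.
$$
We check its properties with Lemma~\ref{lem:moreau}.
\begin{itemize}
\item Let $x\in Q_1$. Then $Y(x)$ lies in the interior of $Q_2$, where $F=h$. So $\E F(x)=\E h(x)=W(x)$. Also $\E G(x)=0$, because $G\ge0$ and $G(x)=0$.
\item Let $x\notin Q_8$. Then $P_G(x)\notin Q_7$, so $F=G$ near $P_G(x)$. Hence $\widetilde W(x)=0$.
\item Let $x\in A$. Then $P_F(x)\in A_{r/2}$, and $F$ is piecewise quadratic near this point. So $\E F$ is a spline near $x$. The function $\E G$ is a spline everywhere.
\item The gradient $\nabla\widetilde W=P_G-P_F$ is bounded by $1$ and is $4$-Lipschitz. Since $\widetilde W$ is supported in $Q_8$, we get $\|\widetilde W\|\le8$.
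\end{itemize}
The theorem follows with $C=8/\delta$.
\end{proof}

We will use the theorem in the following form.

\begin{corollary}\label{cor:local}
Let $S$ be smooth near $Q_9$, and let $S_k\to S$ in $W^{2,\infty}(Q_9)$. Suppose that all the $S_k$ are splines near a fixed open set $O\subset\Int Q_9$, and let $A\subset O$ be compact. Then there are functions $\widetilde S_k\to S$ in $W^{2,\infty}(Q_9)$ which equal $S_k$ outside $Q_8$ and are splines near $A\cup\Int Q_1$.
\end{corollary}

\begin{proof}
There are splines $R_k$ on $\R^d$ with $R_k\to S$ in $W^{2,\infty}(Q_9)$. Indeed, $S$ is a $C^2$ limit of polynomials on $Q_9$, and each polynomial is a finite sum of terms $\pi(w\cdot x)$ with $\pi$ a polynomial in one variable. It suffices to replace each $\pi'$ by a fine piecewise linear interpolant and to integrate.

Let $\zeta\in C_c^\infty(\Int Q_9)$ equal $1$ on $Q_{17/2}$, and put $W_k=\zeta(R_k-S_k)$. Then $\|W_k\|\to0$. Choose $0<r<\frac12$ with $(A\cap Q_8)_r\subset O$. Apply Theorem~\ref{thm:cutoff} to $W_k$ and $A\cap Q_8$, and take $\widetilde S_k=S_k+\widetilde W_k$. This function equals $R_k$ on $Q_1$, and it has the required properties.
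\end{proof}

\section{Smooth Lagrangians as limits of polyhedral ones}\label{sec:approx}

\subsection{The main result}
If $f:M\to\C^n$ is a smooth isotropic immersion, its {\it symplectic normal bundle} is the Hermitian complement $\nu$ of $df(TM)\otimes\C$. For a Lagrangian immersion, $\nu=0$.

\begin{theorem}\label{thm:main}
Let $M$ be a closed manifold with a smooth triangulation $\T$, and let $f:M\to\R^{2n}$ be a smooth isotropic immersion. Assume that $f$ is Lagrangian, or that $\dim M=2$, or more generally that $\nu$ is the complexification of a real bundle. Then there are subdivisions of $\T$ and polyhedral isotropic immersions $F_k$ on them such that
\begin{enumerate}
\item $F_k\to f$ in $W^{1,\infty}(M)$;
\item $F_k$ has the same periods as $f$;
\item $F_k$ is an embedding if $f$ is an embedding.
\end{enumerate}
\end{theorem}

We first make the image polyhedral, and then adjust the parametrization.

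\subsection{Making the image polyhedral}
Let $f:L\to\R^{2n}$ be a smooth Lagrangian immersion, where $L$ need not be compact. An {\it approximating sequence} is a sequence of locally Lipschitz isotropic maps $f_k\to f$ in $W^{1,\infty}_{\rm loc}(L)$. We discard finitely many terms whenever convenient.

We say that $f_k$ is {\it polyhedral near $x$} if it maps a neighborhood of $x$ into finitely many affine $n$-planes. The sequence is {\it polyhedral on a set $A$} if there is an open set $O\supset A$, independent of $k$, near which every $f_k$ is polyhedral.

Let $x_0\in L$. After a translation and a unitary map, $f(x_0)=0$ and the tangent plane there is $\{p=0\}$. After a dilation, $q\circ f$ identifies a neighborhood of $x_0$ with a neighborhood of $Q_{10}\subset\R^n$. We call this a {\it graph chart}. In it, $f(q)=(q,\nabla S(q))$ for a smooth function $S$.

Let $q_k$ be the restriction of $q\circ f_k$ to $Q_{10}$. By Lemma~\ref{lem:lip}, the map $p\circ f_k\circ q_k^{-1}$ is defined on $Q_9$ and tends to $\nabla S$ in $W^{1,\infty}(Q_9)$. Its Jacobian is symmetric almost everywhere, since $f_k$ is isotropic. Hence
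\begin{equation}\label{eq:graph}
f_k=(q_k,\nabla S_k\circ q_k)\ \text{ on }q_k^{-1}(Q_9),
\qquad S_k\to S\ \text{ in }W^{2,\infty}(Q_9).
\end{equation}
By Lemma~\ref{lem:select}, if $q_k(x)\in\Int Q_9$, then $f_k$ is polyhedral near $x$ if and only if $S_k$ is a spline near $q_k(x)$.

The integral of $p\cdot dq$ over the image of a Lipschitz path in this chart is the increment of $S_k\circ q_k$. It follows that the periods of $f_k$ are invariant under homotopies of loops in any fixed compact set, once $k$ is large.

\begin{lemma}\label{lem:global}
Let $(f_k)$ be an approximating sequence that is polyhedral on a closed set $A\subset L$, and let $Z\subset L$ be compact. There is an approximating sequence $(\tilde f_k)$ that is polyhedral on $A\cup Z$, has the same periods as $(f_k)$, and agrees with $(f_k)$ outside a fixed compact set.
\end{lemma}

\begin{proof}
The set $Z$ is covered by the cubes $Q_{1/2}$ of finitely many graph charts, which depend only on $f$. By induction, we may assume that $Z=Q_{1/2}$ in one chart.

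Let $O\supset A$ be an open set near which all the $f_k$ are polyhedral. Choose a compact neighborhood $A'$ of $A\cap Q_{17/2}$ and an open set $O'$ with
$$
A'\subset O'\Subset O\cap\Int Q_9.
$$
For large $k$ we have $q_k^{-1}(O')\subset O$, so $S_k$ is a spline near $O'$. Let $\widetilde S_k$ be given by Corollary~\ref{cor:local} for $A'$ and $O'$. Define
$$
\tilde f_k=(q_k,\nabla\widetilde S_k\circ q_k)\ \text{ on }q_k^{-1}(Q_9),
\qquad \tilde f_k=f_k\ \text{ elsewhere}.
$$
For large $k$, this changes $f_k$ only inside $Q_{33/4}$. The new maps are isotropic and tend to $f$ in $W^{1,\infty}_{\rm loc}$. Their periods are unchanged, because $\widetilde S_k-S_k$ has compact support in the chart.

Since $q_k\to\id$ uniformly, $\tilde f_k$ is polyhedral near $Q_{3/4}$ and near a fixed neighborhood of $A\cap Q_{17/2}$. It is also polyhedral near $O\setminus Q_{33/4}$. Together these sets contain a fixed neighborhood of $A\cup Z$.
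\end{proof}

\subsection{Making the parametrization piecewise linear}

\begin{lemma}\label{lem:param}
Let $M$ be a closed manifold with a smooth triangulation $\T$, and let $\iota:M\to L$ be smooth. Suppose that the approximating sequence $(f_k)$ is polyhedral on $\iota(M)$. Then there are maps $\iota_k\to\iota$ in $W^{1,\infty}$ such that $f_k\circ\iota_k$ is affine and isotropic on the simplices of a subdivision of $\T$.
\end{lemma}

\begin{proof}
Cover $M$ by finitely many compact sets, each contained in $U=\iota^{-1}(\Int Q_1)$ for some graph chart. Starting from $\iota_k=\iota$, we treat these sets one at a time. Let $Z\subset U$ be the current set. On $U$ we have
$$
f_k\circ\iota_k=(u_k,\nabla S_k\circ u_k),\qquad u_k=q_k\circ\iota_k.
$$
For large $k$, the function $S_k$ is a spline near the values of $u_k$. Hence $f_k\circ\iota_k$ is CPWL near a point, with respect to $\T$, exactly when $u_k$ is.

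Let $\varphi\ge0$ be a CPWL function with compact support in $U$ that equals $1$ near $Z$. On a neighborhood of its support, $u_k$ tends in $W^{1,\infty}$ to the smooth map $u=q\circ f\circ\iota$. So do the linear interpolants $v_k$ of $u$ on the grids $\T_k$. Let $\varepsilon_k$ be the maximum of $|v_k-u_k|$ on the support of $\varphi$, and put, componentwise,
$$
\tilde u_k=u_k+\max\big\{-\varepsilon_k\varphi,\ \min\{v_k-u_k,\ \varepsilon_k\varphi\}\big\}.
$$
The added term vanishes where $\varphi=0$, and it tends to zero in $W^{1,\infty}$. The map $\tilde u_k$ equals $v_k$ near $Z$, and it is CPWL wherever $u_k$ is. Replace $\iota_k$ by $q_k^{-1}\circ\tilde u_k$ on $U$. By Lemma~\ref{lem:lip}, we still have $\iota_k\to\iota$.

After the last step, $f_k\circ\iota_k$ is CPWL on $M$. Locally its image lies in the graphs of the gradients of finitely many quadratic polynomials. These graphs are Lagrangian planes, so each affine piece is isotropic.
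\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Over a surface, a complex bundle of positive rank is the sum of its determinant line and a trivial bundle. The line $\det\nu$ is dual to $(\det TM)\otimes\C$, so it is a complexification. Thus in all cases $\nu\cong V\otimes\C$ for a real bundle $V$ over $M$.

Consider the zero sections $M\subset V\subset T^*V$. The isotropic submanifold $M\subset T^*V$ also has symplectic normal bundle $V\otimes\C$. By the isotropic neighborhood theorem \cite{Weinstein}, $f$ extends to a symplectic immersion of a neighborhood of $M$ in $T^*V$. It therefore extends to a Lagrangian immersion of a neighborhood $L$ of $M$ in $V$. If $f$ is Lagrangian, then simply $L=M$.

Apply Lemma~\ref{lem:global} to the constant sequence, with $A=\emptyset$ and $Z=M$. Then apply Lemma~\ref{lem:param} to the inclusion $\iota:M\to L$, and put $F_k=f_k\circ\iota_k$. Lemma~\ref{lem:lip} gives (1). Since $\iota_k$ is homotopic to $\iota$ by a small homotopy, (2) holds.

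By Lemma~\ref{lem:lip}(2), there is $\eta>0$ such that, for large $k$, the map $F_k$ separates distinct points at distance less than $\eta$. In particular, it is locally injective. If $f$ is injective, uniform convergence shows that $F_k$ also separates points at distance at least $\eta$. This proves (3).
\end{proof}

We recall the Gromov--Lees theorem \cite{Gromov86,Lees,EMish}. Let $L$ be a closed $n$-manifold. The regular homotopy classes of smooth Lagrangian immersions $L\to\R^{2n}$ correspond bijectively to the homotopy classes of trivializations of $TL\otimes\C$. Moreover, if this bundle is trivial, every continuous map $L\to\R^{2n}$ is a uniform limit of such immersions. Theorem~\ref{thm:main} transfers the last statement to polyhedra.

\begin{corollary}\label{cor:GL}
Let $L$ be a closed $n$-manifold with a smooth triangulation $\T$, and suppose that $TL\otimes\C$ is trivial. Then every continuous map $L\to\R^{2n}$ is a uniform limit of polyhedral Lagrangian immersions on subdivisions of $\T$.
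\end{corollary}

\section{Lagrangians with conical points}\label{sec:cone}

In this section, we show that finitely many simplices also suffice near a conical singularity. Let $n\ge2$. A smooth embedding $j:S^{n-1}\to S^{2n-1}$ is Legendrian exactly when its cone
$$
c(y)=|y|\,j(y/|y|),\qquad y\in\R^n\setminus\{0\},
$$
is Lagrangian.

Let $L$ be a closed manifold. A continuous map $f:L\to\R^{2n}$ is a {\it Lagrangian immersion with conical points} if it is a smooth Lagrangian immersion outside a finite set $X$ and has the following form near each $x\in X$. There is a coordinate ball $\{|y|<4\}$ centered at $x$, smooth away from the center, in which $f=f(x)+b\,c$ for some $b>0$ and some cone $c$ as above. The embedding $j$ is the {\it link} at $x$. We take these balls to be disjoint.

\begin{lemma}\label{lem:cone}
The cone $c$ has an approximating sequence $(c_k)$ that is polyhedral on $\R^n\setminus\{0\}$ and satisfies $c_k(ty)=t\,c_k(y)$ for $t>0$.
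\end{lemma}

\begin{proof}
We start from $c_k=c$ and run the induction of Lemma~\ref{lem:global} over a finite cover of $S^{n-1}$, keeping all maps homogeneous. Only the charts need to be changed.

Let $\theta_0\in S^{n-1}$. After a unitary map, $j(\theta_0)=(e_1,0)$ and the tangent plane of the cone there is $\{p=0\}$. Write $q=(q^1,q')$. For a large constant $a$, the function $\xi=aq'/q^1$, composed with $c$, identifies a neighborhood of $\theta_0$ in $S^{n-1}$ with a neighborhood of $Q_{10}\subset\R^{n-1}$.

For a homogeneous approximating sequence, $\xi\circ c_k\to\id$ in $W^{1,\infty}(Q_{10})$. By Lemma~\ref{lem:lip}, this part of $c_k$ parametrizes a graph $p=p_k(q)$ over the cone $\{q^1>0,\ \xi\in Q_9\}$. The map $p_k$ is homogeneous of degree one and has symmetric Jacobian. So it is the gradient of
\begin{equation}\label{eq:homog}
S_k(q)=\tfrac12\,q\cdot p_k(q)=(q^1)^2\,s_k(aq'/q^1),
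\end{equation}
where the last equality defines $s_k$. The functions $s_k$ converge in $W^{2,\infty}(Q_9)$ to the corresponding smooth function for $c$.

Formula \eqref{eq:homog} turns a quadratic polynomial on a polytope into a quadratic form on a polyhedral cone. Hence $S_k$ is a spline near $q$ exactly when $s_k$ is a spline near $aq'/q^1$. Apply Corollary~\ref{cor:local} to $s_k$ in dimension $n-1$, with the sets chosen as in Lemma~\ref{lem:global}. Define $\widetilde S_k$ from $\tilde s_k$ by \eqref{eq:homog}, and replace $p_k$ by $\nabla\widetilde S_k$. This is the induction step, and it preserves homogeneity.
\end{proof}

\begin{theorem}\label{thm:cone}
Let $f:L\to\R^{2n}$ be a Lagrangian immersion with conical points. Then $f$ is a uniform limit of maps $f_k$, each of which is a polyhedral Lagrangian immersion for some finite triangulation of $L$. They have the same periods as $f$, and they are embeddings if $f$ is injective. At a conical point with link $j$, the image of $f_k$ is locally the cone over a map $j_k:S^{n-1}\to S^{2n-1}$, and $j_k\to j$ in $W^{1,\infty}$.
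\end{theorem}

\begin{proof}
We first insert the cones of Lemma~\ref{lem:cone}. Work at one conical point, normalized so that $f=c$. By the Lagrangian neighborhood theorem \cite{Weinstein}, $c$ extends to a symplectic embedding $\Phi$ of a fiberwise convex neighborhood of the zero section of $T^*(\R^n\setminus\{0\})$. On the shell $\frac12\le|y|\le4$ we have
$$
\Phi^{-1}\circ c_k=(a_k,b_k)\longrightarrow(\id,0)\quad\text{in }W^{1,\infty}.
$$
So $\beta_k=b_k\circ a_k^{-1}$ is a closed Lipschitz $1$-form on $D=\{1\le|y|\le3\}$, and it tends to zero in $W^{1,\infty}(D)$.

This form is exact. Indeed, the primitive $\lambda=\frac12\omega(z,dz)$ of $\omega$ pulls back to zero under every homogeneous isotropic map. Applied to $c$, this shows that $\Phi^*\lambda$ differs from the canonical primitive on the cotangent bundle by an exact form. Applied to $c_k$, it then shows that $\beta_k=d\sigma_k$. We may take $\sigma_k\to0$ in $W^{2,\infty}(D)$.

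Let $\zeta$ be smooth, equal to $1$ for $|y|\le\frac32$ and to $0$ for $|y|\ge\frac52$. Regarding $1$-forms as sections, define
$$
f_k=\Phi\circ d(\zeta\sigma_k)\circ\big(\id+\zeta(a_k-\id)\big)
\qquad\text{for }\tfrac54\le|y|\le\tfrac{11}4.
$$
This map is isotropic. It equals $c_k$ near the inner boundary and $f$ near the outer one. Extend it by $c_k$ inside and by $f$ outside, and do the same at every point of $X$. We obtain an approximating sequence on $L\setminus X$ that is polyhedral on the union $A$ of the sets $\{0<|y|\le1\}$.

Now apply Lemma~\ref{lem:global}, with $Z$ the complement of the open unit balls. The resulting maps, still denoted by $f_k$, are polyhedral near every point of $L\setminus X$. They agree with the cones $c_k$ on fixed neighborhoods of the points of $X$. In particular, they extend continuously to $L$ and converge uniformly to $f$.

The maps $j_k=c_k/|c_k|$ on $S^{n-1}$ tend to the embedding $j$ in $W^{1,\infty}$. They are therefore injective for large $k$, and so are the $c_k$. Together with Lemma~\ref{lem:lip}(2), this shows that $f_k$ is injective on each member of a fixed finite open cover of $L$. As in the proof of Theorem~\ref{thm:main}, $f_k$ is injective if $f$ is. The periods are unchanged, since every loop can be moved off the coordinate balls.

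By compactness of $S^{n-1}$, the image of $c_k$, with the origin added, is a finite union of polyhedral Lagrangian cones. Away from $X$, the local images of $f_k$ are graphs of gradients of splines. Thus $f_k$ maps a neighborhood of each point homeomorphically onto a polyhedron. These local maps give $L$ a piecewise linear structure for which $f_k$ is piecewise linear. Since $L$ is compact, this structure has a finite triangulation on whose simplices $f_k$ is affine \cite{Hudson}.
\end{proof}

\section{Polyhedral Lagrangians without smooth counterparts}\label{sec:exotic}

\subsection{Exact embeddings and spheres}
Gromov \cite{Gromov85} proved that no closed manifold has a smooth exact Lagrangian embedding in $\R^{2n}$. A single conical point changes this.

\begin{theorem}[Eliashberg and Murphy {\cite[Theorem 1.1 and \S6]{EM}}]\label{thm:EM}
Let $L$ be a closed connected smooth manifold of dimension $n\ge3$, and let $x\in L$. If $T(L\setminus\{x\})\otimes\C$ is trivial, then $L$ has an exact Lagrangian embedding in $\R^{2n}$ with one conical point, at $x$.
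\end{theorem}

It does not matter whether the cone is taken in a Darboux chart or in linear coordinates. After the chart is restricted to a smaller ball, it extends to a symplectomorphism of $\R^{2n}$, and we may compose the embedding with the inverse of that map.

\begin{theorem}\label{thm:exact}
Every manifold $L$ as in Theorem~\ref{thm:EM} is homeomorphic to an embedded exact polyhedral Lagrangian in $\R^{2n}$. This includes $S^n$ for $n\ge3$, and every closed connected orientable smooth manifold of dimension $3$ or $4$.
\end{theorem}

\begin{proof}
The first assertion follows from Theorems~\ref{thm:EM} and~\ref{thm:cone}. A punctured sphere is contractible. In the other cases, $L\setminus\{x\}$ has the homotopy type of a complex of dimension at most three. Over such a complex, a complex vector bundle with trivial determinant is trivial. The determinant of $TL\otimes\C$ is trivial when $L$ is orientable.
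\end{proof}

For example, $\C P^2$ embeds in $\R^8$ as a polyhedral Lagrangian. It does not even have a smooth Lagrangian immersion there, because its first Pontryagin class is nonzero.

For spheres we can treat all dimensions. The obstruction below is known for surfaces that are smooth away from conical points (see \cite{EM,NS}), and we reduce to that case.

\begin{theorem}\label{thm:sphere}
There is an embedded polyhedral Lagrangian $n$-sphere in $\R^{2n}$ if and only if $n\ne2$.
\end{theorem}

\begin{proof}
For $n=1$ take a triangle, and for $n\ge3$ use Theorem~\ref{thm:exact}. Suppose that $\Sigma\subset\R^4$ is an embedded polyhedral Lagrangian sphere.

We first round the edges. Choose affine symplectic coordinates in which a given edge lies on the $q^1$-axis. The two adjacent faces lie in $\{p^1=0\}$, and their half-planes project to two distinct rays in the $(q^2,p^2)$-plane. After a rotation of that plane, the rays form a graph $p^2=b|q^2|$. So near the open edge, $\Sigma$ is the graph of the gradient of $\frac b2q^2|q^2|$. Replace this function by
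$$
w(q^1)^2\,\sigma\big(q^2/w(q^1)\big).
$$
Here $\sigma$ is smooth with $\sigma(t)=\frac b2t|t|$ for $|t|\ge1$, and $w=\varepsilon w_0$. The function $w_0$ is smooth and positive on the open edge, and near each endpoint it equals the distance to that endpoint. The change takes place within distance $O(w)$ of the edge, and it is homogeneous near both endpoints. For small $\varepsilon$, the regions of change are disjoint and meet no other faces. We obtain an embedded Lagrangian sphere with conical points.

Let $K_1,\dots,K_m$ be its links, which are oriented Legendrian knots. Let $\Sigma_0$ be the part of the sphere outside small balls around the conical points. Choose a tangent vector field $v$ on $\Sigma_0$ with nondegenerate zeros that is radial near the boundary. Push $\Sigma_0$ off itself along $iv$, and extend the push-off conically in the balls. Each zero of $v$ contributes minus its index to the intersection number, and the indices add up to $2-m$. The ball around the $l$-th point contributes the linking number of $K_l$ with its Reeb push-off, which is the Thurston--Bennequin number $\tb(K_l)$. Closed surfaces in $\R^4$ have intersection number zero, so
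$$
\sum_{l=1}^m\tb(K_l)=2-m.
$$
The Legendrian connected sum $K=K_1\#\cdots\#K_m$ has $\tb(K)=\sum_l\tb(K_l)+m-1$ \cite{EH}. Hence $\tb(K)=1$.

On the other hand, join the balls into one ball by thin tubes along arcs in $\Sigma_0$. The rest of the sphere is a smooth disc in the complementary ball of $S^4$, so $K$ is smoothly slice, as in \cite{FM}. Every Legendrian representative of a smoothly slice knot has $\tb\le-1$ \cite{Rudolph}. This is a contradiction.
\end{proof}

\subsection{The conjecture of Jauberteau and Rollin}
Let $\Sigma$ be a closed oriented surface with a triangulation $\T$. Let $\I(\T)$ be the space of polyhedral isotropic immersions $\Sigma\to\R^{2n}$ on $\T$, with the topology given by the nodal values. Jauberteau and Rollin \cite[\S1.3]{JR} conjectured that, up to subdividing $\T$, this space is homotopy equivalent to the space of smooth isotropic immersions.

One may read this as a statement about some subdivision. One may also read it as a statement about the direct limit $\I_\infty$ of the spaces $\I(\T')$ over all subdivisions $\T'$. The first reading fails for a simple reason, and the second fails because of Theorem~\ref{thm:cone}.

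\begin{theorem}\label{thm:JR}
Let $n=2$, and let $\T$ be any triangulation of $\Sigma$.
\begin{enumerate}
\item If $\Sigma$ is a torus, every $\I(\T')$ has finitely many components, while the space of smooth isotropic immersions has infinitely many.
\item If $\Sigma$ is a sphere, $\I_\infty$ has infinitely many components, while the space of smooth isotropic immersions is connected. This remains true if only locally flat polyhedral immersions are admitted.
\end{enumerate}
\end{theorem}

\begin{proof}
By the Gromov--Lees theorem, the components of the smooth space correspond to $[\Sigma,U(2)]\cong H^1(\Sigma;\mathbb Z)$. Isotropy and local injectivity are first-order conditions on the nodal values. So $\I(\T')$ is semialgebraic, and it has finitely many components. This proves (1) and the smooth part of (2).

Fix $x\in\Sigma$, and let $F\in\I(\T')$. The link of $F$ at $x$ is an embedded oriented polygon in $S^3$. Its edges are arcs of great circles in Lagrangian planes, so they are tangent to the standard contact planes. Trivialize these planes by the vector field $(-\bar z_2,\bar z_1)$. Since the polygon is embedded, its tangent turns at each corner by an angle in $(-\pi,\pi)$. The total turning, divided by $2\pi$, is an integer $\rot(F,x)$. It is unchanged by subdivision and depends continuously on the nodal values. Hence it is locally constant on $\I_\infty$. We show that it is unbounded.

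Let $j:S^1\to S^3$ be a smooth Legendrian unknot with rotation number $m$. Every integer $m$ can be obtained by stabilization. Let $\gamma:[0,1]\to\C$ be a smooth immersed curve that vanishes exactly at its endpoints and is affine near them. Put
$$
f(t,\theta)=\gamma(t)\,j(\theta).
$$
The vectors $j$ and $j'$ are Hermitian orthogonal. So $f$ is a Lagrangian immersion for $0<t<1$, and it defines an immersed Lagrangian sphere with two conical points. Their links are rotations of $j$, up to orientation.

Apply Theorem~\ref{thm:cone}. For large $k$, the links of $f_k$ at these two points are $W^{1,\infty}$-close to the smooth links. They are therefore unknotted and have rotation numbers $\pm m$. At all other points, $f_k$ is locally a graph. Thus $f_k$ is locally flat. Any two triangulated $2$-spheres with marked points are piecewise linearly homeomorphic. We may therefore regard $f_k$ as an element of $\I_\infty$ with one of the two points at $x$. Then $|\rot(f_k,x)|=|m|$, which proves (2).
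\end{proof}

\section{Conclusion}\label{sec:conclusion}

Matching the gradient jumps of finite element functions with those of ReLU networks gives a stable way to localize $C^1$ quadratic splines in any dimension. Through generating functions, it yields polyhedral approximations of all closed smooth Lagrangians and all closed isotropic surfaces in $\R^{2n}$.

The polyhedral theory is strictly more flexible than the smooth one, because a vertex can carry a nontrivial Legendrian link. Such vertices produce exact Lagrangian embeddings in every dimension $n\ge3$, and they produce extra components in the space of immersed surfaces in $\R^4$.

Our argument gives no bound on the number of simplices needed for a given accuracy. It also does not cover isotropic submanifolds of dimension at least three whose symplectic normal bundle is not a complexification. Finally, it would be interesting to know whether the conjecture of Jauberteau and Rollin becomes true in the limit under a suitable restriction on the links.

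\begin{appendices}
\section{Proof of Lemmas}

\subsection{Proof of Lemma~\ref{lem:select}}
\begin{proof}
Work on a small cube around $x$. The planes that do not project onto $\R^d$ have nowhere dense projections. By continuity, the graph lies in the union of the other planes, which are the graphs of distinct affine maps $A_1,\dots,A_m$. For each $i\ne j$, choose a hyperplane containing $\{A_i=A_j\}$. On each open cell of the resulting arrangement, the values of the $A_i$ are pairwise distinct. By connectedness, $u$ equals a single $A_i$ on that cell, and hence on its closure.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:lip}}
\begin{proof}
For (1), write
$$
u_k\circ v_k-u\circ v=(u_k-u)\circ v_k+(u\circ v_k-u\circ v).
$$
Locally, the first term tends to zero together with its Lipschitz constant. So does the second, by the chain rule and the continuity of $Du$.

For (2), an immersion satisfies $|u(x)-u(y)|\ge b|x-y|$ on a small ball, for some $b>0$. For large $k$ we have $\Lip(u_k-u)<b$ on that ball.

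For (3), we have $\Lip(u_k-\id)\le\frac12$ and $|u_k-\id|\le1$ on $Q_{10}$ for large $k$. If $z\in Q_9$, then $x\mapsto z-(u_k(x)-x)$ is a contraction of $Q_{10}$, and its fixed point is a preimage of $z$. The convergence follows from $u_k^{-1}-\id=-(u_k-\id)\circ u_k^{-1}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:moreau}}
\begin{proof}
The function $\Psi=F+\frac12|y|^2$ is strongly convex with modulus $\frac12$. Its Legendre transform $\Psi^*$ is therefore $C^1$, with the $2$-Lipschitz gradient $P_F$. We have $\E F=\frac12|x|^2-\Psi^*$. Comparing $y=P_F(x)$ with $y+t(x-y)$ and letting $t\downarrow0$ gives $|x-y|\le\Lip F$. This proves (1).

In (2), the point $P_G(x)$ is a local minimizer of the convex function $F+\frac12|x-\cdot|^2$. Hence it is the global minimizer.

For (3), triangulate a neighborhood of $P_F(x)$ so that $F$ is quadratic on each simplex. For $x'$ near $x$, the point $P_F(x')$ lies in the relative interior of a simplex $\tau$ of some dimension. It is then the unique critical point, on the affine hull of $\tau$, of the strongly convex quadratic polynomial $F|_\tau+\frac12|x'-\cdot|^2$. For fixed $\tau$, this critical point is an affine function of $x'$. By Lemma~\ref{lem:select}, $P_F$ is CPWL near $x$. By (1), $\E F$ is a spline near $x$.
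\end{proof}
\end{appendices}

\end{document}
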